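# All automorphisms of P(ω)/fin are trivial in the random model

Claude

*Autonomous unpublished manuscript*

**Abstract.** After adding more than 𝔠 random reals to any model of ZFC, every automorphism of P(ω)/fin is trivial. The same conclusion follows if the continuum is real-valued measurable. As a further application, it is consistent with arbitrarily large continuum that all automorphisms of the Calkin algebra are inner.

## 1. Introduction

An automorphism of P(ω)/fin is *trivial* if it is induced by an *almost permutation*, that is, a bijection between cofinite subsets of ω.

### Previous results

Rudin [R] constructed nontrivial automorphisms from CH. Shelah [Sh] proved it consistent that all automorphisms are trivial. Triviality follows from PFA [SS1], from OCA + MA [V], and from Todorčević's OCA alone [DFV]. Forcing constructions designed for the purpose give triviality together with 𝔡 = ℵ₁ (Farah–Shelah [FS]) or with 𝔠 > ℵ₂ (Dow [D]).

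In the classical forcing models, the known results go the other way. There are nontrivial automorphisms in the Cohen model [SS2], in larger Cohen models [BD2], and in the Sacks, Silver, Miller, Laver and Mathias models [SS3, BD1]. Brian and Dow [BD1, §1] ask in which familiar models all automorphisms are trivial, and which familiar axioms imply this. To my knowledge the case of the random model was open.

For the Calkin algebra, CH gives outer automorphisms (Phillips–Weaver [PW]), while OCA makes all automorphisms inner (Farah [F]). I know of no previous model with 𝔠 > ℵ₂ in which they are all inner.

### New results

Let $\mathbb M_\kappa$ be the measure algebra of $2^\kappa$.

**Theorem A.** Let $V\models$ ZFC, let $\kappa>\mathfrak c^V$, and let $G$ be $\mathbb M_\kappa$-generic over $V$. In $V[G]$, every automorphism of P(ω)/fin is trivial. In particular this holds in the random model, where $V\models$ CH and $\kappa=\aleph_2$.

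The bound on κ is sharp in general, since adding ℵ₁ random reals preserves CH.

**Theorem B.** Suppose that some set carries an atomless, countably additive probability measure defined on all its subsets. Then every automorphism of P(ω)/fin is trivial. In particular this holds if 𝔠 is real-valued measurable.

**Theorem C.** If $V\models\mathrm{OCA}+\mathfrak c=\aleph_2$ and $\kappa\ge\aleph_3$, then $\mathbb M_\kappa$ forces that every automorphism of the Calkin algebra is inner. Hence this statement is consistent, relative to ZFC, with arbitrarily large continuum.

### Method

The starting point is the approach of Borodulin-Nadzieja and Sobota [BS], which builds on Solovay [So]. They treat a name for a subset of ω as a sequence of events and measure it by an ultrafilter limit of probabilities. The Borel–Cantelli lemmas then turn information about measure into almost disjointness from ground-model sets.

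We use this mechanism to obtain rigidity. An automorphism that preserves the ground model must preserve such almost disjointness, so it must respect correlations between the events in a name. This forces it to be trivial.

The idea of using a random real to glue local trivializations appears in [FS]. The colouring and the even/odd decomposition in §8 are adapted from [F].

## 2. Random sets

Fix an atomless probability space $(\Omega,\mathbb P)$. A *random set* is a measurable map $X:\Omega\to P(\omega)$. Constant maps are called *deterministic*. The relations $=^*$ and $\subseteq^*$ mean equality and inclusion modulo finite sets, almost surely. Let $\mathfrak A$ be the Boolean algebra of random sets modulo $=^*$.

For an event $e$, let $\bar e$ be the random set equal to ω on $e$ and to ∅ elsewhere. Call an automorphism Φ of $\mathfrak A$ *admissible* if it fixes every $\bar e$ and maps the deterministic classes onto the deterministic classes. We write $\Phi(X)$ for a representative of the image of $X$, chosen deterministic when $X$ is.

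Sections 2–5 prove the following theorem of ZFC.

**Theorem 1.** Every admissible automorphism is induced by a deterministic almost permutation.

Fix an admissible Φ. For pairwise disjoint sets $C_k$, write $C[X]=\bigcup_{k\in X}C_k$.

We use one elementary observation twice. If $h:T\to S$ is a map between countably infinite sets and $Z\mapsto h^{-1}[Z]$ induces an isomorphism $P(S)/\mathrm{fin}\to P(T)/\mathrm{fin}$, then $h$ restricts to a bijection between cofinite sets. Indeed, its fibres are finite, its range is cofinite by injectivity, and almost all fibres have at most one point by surjectivity.

**Lemma 2.** Let $B_k$ be pairwise disjoint deterministic sets. Let $W_i$ $(i\in\omega)$ be random sets with $W_i\cap B_k=^*\emptyset$ for all $i,k$. There is a deterministic $R$ such that $B_k\subseteq^*R$ for all $k$ and $W_i\cap R=^*\emptyset$ for all $i$.

*Proof.* Choose $m_k$ so that $\bigcup_{i\le k}W_i$ meets $B_k\setminus m_k$ with probability less than $2^{-k}$. Put $R=\bigcup_k(B_k\setminus m_k)$. By Borel–Cantelli, almost surely each $W_i$ meets only finitely many of these pieces, and it meets each in a finite set. ∎

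**Lemma 3.** Let $C_k$ be pairwise disjoint deterministic sets, and let $B_k$ be pairwise disjoint deterministic representatives of $\Phi(C_k)$. For every countable family $\mathcal X$ of random sets there is a deterministic $R$, with $C_k\subseteq^*R$ for all $k$, such that
$$\Phi(A\cap C[X])=^*\Phi(A)\cap B[X]$$
for all $X\in\mathcal X$ and all deterministic $A\subseteq R$.

*Proof.* If $e$ is the event $\{k\in X\}$, then
$$\Phi(C[X])\cap B_k=^*\Phi(\bar e\cap C_k)=^*\bar e\cap B_k=B[X]\cap B_k.$$
Apply Lemma 2 to the sets $\Phi(C[X])\mathbin\triangle B[X]$ for $X\in\mathcal X$, obtaining $R'$. Take $R=\Phi^{-1}(R')$. ∎

## 3. Local triviality on deterministic sets

**Proposition 4.** Every infinite $C\subseteq\omega$ contains an infinite $A$ for which there is an injection $g:A\to\omega$ satisfying $\Phi(Z)=^*g[Z]$ for all deterministic $Z\subseteq A$.

*Proof.* Suppose this fails for $C$. Partition $C$ into infinite sets $C_k$. Choose representatives $B_k$ of $\Phi(C_k)$ that partition $\Phi(C)$, and let $h$ take the value $k$ on $B_k$. A *selector* is a function $f$ with $f(k)\in C_k$ for all $k$. For any selector, each set $\Phi(\operatorname{ran}f)\cap B_k$ is finite.

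For $j\ge1$, define $i(j)$ by $2^{i(j)}\le j<2^{i(j)+1}$. Choose random sets $D_i$ $(i\ge0)$ and $D'_j$ $(j\ge1)$ such that all their membership events are mutually independent and
$$\mathbb P(k\in D_i)=2^{-i},\qquad \mathbb P(k\in D'_j)=2^{-i(j)}.$$

We construct deterministic infinite sets $\omega=S_1\supseteq S_2\supseteq\cdots$, selectors $f_j$ with pairwise disjoint ranges, and deterministic sets $T_j$. With $A_j=f_j[S_{j+1}]$, they will satisfy:

- **(a)** $T_j=^*\Phi(A_j)$, the map $h$ is injective on $T_j$, and $h[T_j]\subseteq S_j\setminus S_{j+1}$.
- **(b)** $\Phi(A_j\cap C[X])=^*T_j\cap h^{-1}[X]$ for $X\in\{D_{i(j)},D'_j\}$.

Given $S_j$, apply Lemma 3 to $\{S_j,D_{i(j)},D'_j\}$. Choose a selector $f_j$ whose range lies in the resulting $R$ and avoids the earlier ranges. Then
$$T:=\Phi(\operatorname{ran}f_j)\cap h^{-1}[S_j]=^*\Phi(f_j[S_j]),$$
and $h$ is finite-to-one on $T$. Consider the two unital homomorphisms $P(S_j)/\mathrm{fin}\to P(T)/\mathrm{fin}$ given by
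$$Z\mapsto\Phi(f_j[Z]),\qquad Z\mapsto T\cap h^{-1}[Z].$$

The first is an isomorphism. If they were equal, the observation in §2 would give the conclusion of the proposition on a cofinite subset of $f_j[S_j]$. So they differ. Since both preserve complements, there is $Z\subseteq S_j$ for which $(T\cap\Phi(f_j[Z]))\setminus h^{-1}[Z]$ is infinite.

Let $T_j$ be an infinite subset of this set on which $h$ is injective. Choose $S_{j+1}\subseteq Z$ with $\Phi(f_j[S_{j+1}])=^*T_j$. Then (a) holds, and (b) holds because $A_j\subseteq R$. This completes the recursion.

Now define
$$X=\bigcup_j\big(A_j\cap C[D_{i(j)}]\big),\qquad X'=\bigcup_j\big(A_j\cap C[D'_j]\big),$$
$$Y=\bigcup_j\big(T_j\cap h^{-1}[D_{i(j)}]\big),\qquad Y'=\bigcup_j\big(T_j\cap h^{-1}[D'_j]\big).$$
By (a), the sets $T_j$ are disjoint and $h$ is injective on their union. Therefore **$Y$ and $Y'$ have the same distribution**: each includes points independently, with probability $2^{-i(j)}$ for points of $T_j$.

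By (b), $\Phi(X)\cap T_j=^*Y\cap T_j$ and $\Phi(X')\cap T_j=^*Y'\cap T_j$. Lemma 2 gives a deterministic $R$ that almost contains every $T_j$ and satisfies
$$\Phi(X)\cap R=^*Y\cap R,\qquad \Phi(X')\cap R=^*Y'\cap R.$$
Each $A_j$ is almost contained in $\Phi^{-1}(R)$. We can therefore choose $k_0<k_1<\cdots$ with $k_i\in S_{2^{i+1}}$ such that
$$A:=\{f_j(k_{i(j)}):j\ge1\}\subseteq\Phi^{-1}(R).$$
Note that $f_j(k_{i(j)})\in A_j$.

Consider the $2^i$ points of $A$ with $i(j)=i$. The set $X$ meets them exactly when $k_i\in D_i$, which has probability $2^{-i}$. Hence $X\cap A$ is almost surely finite. The set $X'$ includes the points of $A$ independently, with probabilities summing to $\sum_i2^i2^{-i}=\infty$. Hence $X'\cap A$ is almost surely infinite.

Since $\Phi(A)\subseteq^*R$, it follows that $Y\cap\Phi(A)$ is almost surely finite and $Y'\cap\Phi(A)$ is not. But $\Phi(A)$ is deterministic, so these two random sets have the same distribution. This is a contradiction. ∎

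## 4. Automorphisms fixing the deterministic sets

Fix a nonprincipal ultrafilter $\mathcal U$ on ω and put
$$\nu(X)=\lim_{k\to\mathcal U}\mathbb P(k\in X).$$
This is the expectation of the Solovay measure of $X$, as used in [BS]. It vanishes on almost surely finite sets, so it is a finitely additive probability on $\mathfrak A$.

**Proposition 5.** An admissible automorphism that fixes every deterministic class is the identity.

*Proof.* Suppose Φ fixes the deterministic classes but is not the identity. For deterministic $A$ we have
$$X\cap A=^*\emptyset\iff\Phi(X)\cap A=^*\emptyset.\tag{1}$$

**Step 1: Φ moves a random union of intervals.** There is an $X$ for which $Z=X\setminus\Phi(X)$ is nonzero in $\mathfrak A$. Then $Z\cap\Phi(Z)=^*\emptyset$. Since $Z$ is infinite with positive probability, there is a partition of ω into finite intervals $J_m$ with
$$\inf_m\mathbb P(Z\cap J_m\ne\emptyset)>0.$$
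Shrink $Z$ by keeping only its least point in each interval that it meets. Choose a representative $Z'$ of $\Phi(Z)$ disjoint from $Z$.

The probabilities $\mathbb P(Z'\cap J_m\neq\emptyset)$ do not tend to zero. Otherwise they would be summable on an infinite set $M$, and $A=J[M]$ would violate (1). Fix $\varepsilon>0$ and an infinite $M$ on which they are at least $4\varepsilon$.

Whenever $Z'$ meets $J_m$, at least a quarter of the subsets of $J_m$ meet $Z'$ and miss $Z$. By averaging, for each $m\in M$ there is a deterministic $a_m\subseteq J_m$ with
$$\mathbb P(Z\cap a_m=\emptyset,\ Z'\cap a_m\ne\emptyset)\ge\varepsilon.$$
Let $a=\bigcup_{m\in M}a_m$ and $W=\{m\in M:Z\cap a_m\ne\emptyset\}$. Since $Z\cap a\subseteq J[W]$, some representative $W'$ of $\Phi(J[W])$ contains $Z'\cap a$. Thus
$$\mathbb P(m\notin W,\ W'\cap J_m\ne\emptyset)\ge\varepsilon\qquad(m\in M).\tag{2}$$

**Step 2: a sequence of copies.** Partition $M$ into infinite sets $M_k$. We recursively choose functions $f_j$ $(j\in\omega)$ with pairwise disjoint ranges and $f_j(k)\in M_k$. Write
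$$L_j(X)=\bigcup_{k\in X}J_{f_j(k)},\qquad W_j=\{k:f_j(k)\in W\}.$$
At stage $j$, apply Lemma 3 with $C_k=B_k=J[M_k]$ and $\mathcal X=\{W_i:i<j\}$. Choose $f_j$ so that $L_j(\omega)\subseteq R$. Then
$$\Phi(L_j(W_i))=^*L_j(W_i)\quad(i<j),\qquad \Phi(L_j(W_j))=^*W'\cap L_j(\omega).\tag{3}$$
The second identity holds because $L_j(W_j)=J[W]\cap L_j(\omega)$.

**Step 3: small sets with large images.** For a random set $X$ and an integer $N$, put
$$X^{(N)}=\{k:\ \Phi(L_j(X))\cap J_{f_j(k)}\ne\emptyset\text{ for some }j<N\}.$$
Its class in $\mathfrak A$ does not depend on the representatives chosen. We claim that for each $\delta\in(0,1)$ there are $X$ and $N$ with
$$\nu(X)\le16\delta/\varepsilon,\qquad \nu(X^{(N)})\ge\varepsilon/8.\tag{4}$$

Take $N\ge2/(\varepsilon\delta)$. Let $w(k)\in2^N$ be the random string whose $i$-th digit is 1 exactly when $k\in W_i$. For $s\in2^N$, let $Q_s=\{k:w(k)=s\}$. For each $j<N$, choose representatives $Q_{j,s}$ of $\Phi(L_j(Q_s))$ that partition $L_j(\omega)$. Define
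$$\sigma(k)=\{s:\ Q_{j,s}\cap J_{f_j(k)}\ne\emptyset\text{ for some }j<N\}.$$

Call $j<N$ *active at $k$* if $k\notin W_j$ and $W'$ meets $J_{f_j(k)}$. By (2), the expected number of active indices is at least $\varepsilon N$. Hence, with probability at least $\varepsilon/2$, there are at least $\varepsilon N/2\ge1/\delta$ of them.

By (3), the following holds almost surely for all large $k$. If $j$ is active at $k$, then any point of $W'\cap J_{f_j(k)}$ lies in some $Q_{j,s}$ with
$$s{\restriction}j=w(k){\restriction}j,\qquad s_j=1\ne w(k)_j.$$
So $j$ is the first position at which $s$ differs from $w(k)$, and different active indices give different members of $\sigma(k)$. Consequently
$$\nu(\{k:|\sigma(k)|\ge1/\delta\})\ge\varepsilon/2.$$

In an auxiliary finite probability space, choose $F\subseteq2^N$ by including each string independently with probability δ. Let $X_F=\bigcup_{s\in F}Q_s$. Then $X_F^{(N)}=^*\{k:\sigma(k)\cap F\ne\emptyset\}$. Averaging over $F$ gives
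$$\mathbb E_F\,\nu(X_F)=\delta,\qquad \mathbb E_F\,\nu(X_F^{(N)})\ge\big(1-(1-\delta)^{1/\delta}\big)\frac\varepsilon2\ge\frac\varepsilon4.$$
Thus $\nu(X_F^{(N)})\ge\varepsilon/8$ with probability at least $\varepsilon/8$, while $\nu(X_F)>16\delta/\varepsilon$ with probability at most $\varepsilon/16$. Some $F$ therefore satisfies (4).

**Step 4: diagonalization.** By (4), choose $X_n,N_n$ with $\nu(X_n)<2^{-n}$ and $\nu(X_n^{(N_n)})\ge\varepsilon/8$. Fix representatives of all the sets $\Phi(L_j(X_n))$. There are pairwise disjoint infinite sets $S_n$ such that
$$\mathbb P(k\in X_n)<2^{-n},\qquad \mathbb P(k\in X_n^{(N_n)})>\varepsilon/9\qquad(k\in S_n).$$
The sets $A_n=\bigcup_{j<N_n}L_j(S_n)$ are pairwise disjoint. Put
$$X=\bigcup_n\bigcup_{j<N_n}L_j(X_n\cap S_n),\qquad Y=\bigcup_n\bigcup_{j<N_n}\big(\Phi(L_j(X_n))\cap L_j(S_n)\big).$$
Then $\Phi(X)\cap A_n=^*Y\cap A_n$ for every $n$. Lemma 2 gives a deterministic $R$, almost containing every $A_n$, with $\Phi(X)\cap R=^*Y\cap R$.

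Choose $k_n\in S_n$ so that $b_n=\bigcup_{j<N_n}J_{f_j(k_n)}$ lies in $R$. Then
$$\mathbb P(X\cap b_n\ne\emptyset)<2^{-n},\qquad \mathbb P(Y\cap b_n\ne\emptyset)>\varepsilon/9.$$
For $b=\bigcup_nb_n$, the set $X\cap b$ is almost surely finite. However, $\Phi(X)\cap b=^*Y\cap b$ is infinite with probability at least $\varepsilon/9$. This contradicts (1). ∎

## 5. Proof of Theorem 1

Call a pair $(A,g)$ *good* if it satisfies the conclusion of Proposition 4. For a good pair, apply Proposition 5 to $g^{-1}\circ\Phi$ acting on the random subsets of $A$. This shows that $\Phi(X)=^*g[X]$ for every random $X\subseteq A$.

Let $r$ include each integer independently with probability 1/2, and let $Y=\Phi(r)$. For each $m$ there is at most one $n$ such that
$$\mathbb P\big(\{m\in Y\}\mathbin\triangle\{n\in r\}\big)<1/4,$$
because distinct events $\{n\in r\}$ are at distance 1/2. Let $h(m)$ be this $n$ if it exists, and 0 otherwise.

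If $(A,g)$ is good, then $Y\cap g[A]=^*g[r\cap A]$. Hence $\mathbb P(\{g(n)\in Y\}\mathbin\triangle\{n\in r\})\to0$ along $A$. So $h(g(n))=n$ for almost all $n\in A$.

Let $B$ be deterministic, and suppose $\Phi(B)\setminus h^{-1}[B]$ is infinite. Applying Proposition 4 to its preimage under Φ gives a good pair with
$$A\subseteq^*B,\qquad g[A]\cap h^{-1}[B]=^*\emptyset.$$
This contradicts the preceding paragraph. Thus $\Phi(B)\subseteq^*h^{-1}[B]$. The same inclusion for $\omega\setminus B$ gives $\Phi(B)=^*h^{-1}[B]$.

By the observation in §2, $h$ restricts to an almost permutation. So $X\mapsto h^{-1}[X]$ is an admissible automorphism agreeing with Φ on deterministic sets. By Proposition 5, it equals Φ. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem B.* Let $F:P(\omega)\to P(\omega)$ lift a given automorphism. On the probability space in the hypothesis, every function is measurable. Therefore $X\mapsto F\circ X$ defines an admissible automorphism of $\mathfrak A$. Apply Theorem 1. ∎

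**Corollary 6.** Let $V[G]$ be an extension by an atomless probability algebra. If an automorphism of P(ω)/fin in $V[G]$ extends an automorphism from $V$, then it is induced by an almost permutation in $V$.

*Proof.* Work below any condition forcing the hypothesis, with the normalized measure. A name for a subset of ω corresponds to the random set whose membership events are its Boolean values. Forced equality modulo finite corresponds to $=^*$. By the maximum principle, the name for the automorphism induces an automorphism of $\mathfrak A$. This fixes each $\bar e$, because $\bar e$ is forced to be ∅ or ω. It is therefore admissible, and Theorem 1 applies. ∎

We also need a standard reflection argument. Operators on $\ell_2$ are coded by their matrices, and hence by reals.

**Lemma 7.** In the setting of Theorem A, let $\Phi\in V[G]$ be an automorphism of P(ω)/fin or of the Calkin algebra. There is an intermediate model $V'$ such that Φ extends an automorphism from $V'$, and $V[G]$ is an extension of $V'$ by an atomless probability algebra.

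*Proof.* Represent names for reals by Borel functions of countably many coordinates of $2^\kappa$. Fix in $V$ two maps on such names that lift a name for Φ and its inverse.

A set of at most 𝔠 coordinates supports at most 𝔠 names. Closing off in ω₁ steps gives $S\subseteq\kappa$, with $|S|\le\mathfrak c$, such that the names supported by $S$ are closed under both maps.

Let $V'=V[G{\restriction}S]$. Evaluating the restricted maps in $V'$ shows that Φ restricts to an automorphism belonging to $V'$. By the usual factorization of product measure, $V[G]$ is an $\mathbb M_{\kappa\setminus S}$-extension of $V'$, and $\kappa\setminus S$ is infinite. ∎

Theorem A follows from Lemma 7 and Corollary 6, applied over $V'$. ∎

## 7. The Calkin algebra: block-diagonal subalgebras

Let $H=\ell_2$, with standard basis $(\delta_n)$. Let $\pi:B(H)\to\mathcal Q$ be the quotient by the compact operators, and let $\mathcal D=\pi(\ell_\infty)$ be the diagonal. We identify $u\in\mathbb T^\omega$ with the corresponding diagonal unitary, and write $\operatorname{Ad}u$ for conjugation by $\pi(u)$.

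For a sequence $q=(q_k)$ of orthogonal projections with sum 1, put
$$\mathcal D[q]=\pi\Big(\prod_kq_kB(H)q_k\Big),\qquad s_q(x)=\sum_kx_kq_k\quad(x\in\{\pm1\}^\omega).$$
For a partition $E$ of ω, define $\mathcal D[E]$ using the corresponding diagonal projections.

We use two published results.

- **Johnson–Parrott [JP].** The commutant in $\mathcal Q$ of $\{\pi s_q(x):x\in\{\pm1\}^\omega\}$ is $\mathcal D[q]$. In particular, $\mathcal D$ is maximal abelian.
- **Ulam stability [F, §5], [MV].** For each $\varepsilon>0$ there is $\delta>0$, independent of $n$, with the following property. Suppose a Borel map $\Lambda:M_n\to M_n$ sends contractions to contractions. Suppose that, on contractions, it preserves sums, products, adjoints and multiplication by scalars of modulus at most 1, each up to error δ. Then Λ is within ε of a \*-homomorphism on the unit ball.

The first result has the following consequence.

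> **(†)** If $a\in\mathcal Q$ commutes with every $\pi q_k$, and with $\pi s_q(x)$ for a non-null set of $x$, then $a\in\mathcal D[q]$.

Indeed, the set of all $x$ for which $a$ commutes with $\pi s_q(x)$ is a dense Borel subgroup of $\{\pm1\}^\omega$. If it is non-null, it is open by Steinhaus's theorem, and so it is the whole group.

**Lemma 8.** In the model of Theorem A, every automorphism Φ of $\mathcal Q$ agrees on $\mathcal D$ with an inner automorphism.

*Proof.* Take $V'$ from Lemma 7, and let $\varphi\in V'$ be the restriction of Φ. We use three standard facts about $V[G]$: it contains a random real over $V'$, each of its functions in $\omega^\omega$ is bounded by one from $V'$, and the reals of $V'$ are non-null in it.

In $V'$, partition ω into infinite sets $C_k$, with diagonal projections $p_k$. Lift the projections $\varphi(\pi p_k)$ to orthogonal projections $q_k$. By adding a piece of rank at most one to each, arrange that $\sum_k q_k=1$.

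Let $x\in\{\pm1\}^\omega$ be random over $V'$, and put $s=\pi s_p(x)$ and $s'=\pi s_q(x)$. Let $y$ lift $\Phi(s)$. Each $(y-s_q(x))q_k$ is compact. Apply the bounding property to tails of orthonormal bases of the spaces $q_kH$, fixed in $V'$. This gives a sequence in $V'$ of projections $q'_k\le q_k$, with $q_k-q'_k$ of finite rank, such that
$$\|(y-s_q(x))q'_k\|<2^{-k}.$$
For $R=\sum_kq'_k$ we obtain $\Phi(s)\pi R=s'\pi R$.

In $V'$, let $R'$ lift $\varphi^{-1}(\pi R)$. Each $(1-R')p_k$ is compact, so we can choose $n_k\in C_k$ with $\|(1-R')\delta_{n_k}\|<2^{-k}$. Let $e\in\mathcal D$ be the projection corresponding to $\{n_k:k\in\omega\}$. Then $e\le\pi R'$, so $t:=\varphi(e)\le\pi R$. Hence $\Phi(s)t=s't$ and $t\Phi(s)=ts'$.

For $a\in e\mathcal Qe$ from $V'$, it follows that
$$\Phi([s,a])=[s',\varphi(a)].$$
Moreover, $a$ is annihilated on both sides by each $\pi p_k$, and $\varphi(a)$ by each $\pi q_k$. A Borel set coded in $V'$ that contains $x$ is non-null. Thus (†) gives, in $V'$,
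$$a\in\mathcal D[p]\iff\varphi(a)\in\mathcal D[q].$$
Since $e\mathcal Qe\cap\mathcal D[p]=e\mathcal D$, we have $t\in\mathcal D[q]$ and $\varphi(e\mathcal D)=t\mathcal D[q]t$.

Still in $V'$, lift $t$ to $\sum_kt_k$ with projections $t_k\le q_k$. Each $t_k$ has finite rank, since $t\,\pi q_k=0$. Almost all have rank at most one, since $t\mathcal D[q]t$ is abelian. Consequently there are isometries $w_0,w_1\in\mathcal Q$, with range projections $e,t$, such that
$$w_0\mathcal Dw_0^*=e\mathcal D,\qquad w_1\mathcal Dw_1^*=\varphi(e\mathcal D).$$
The element $v=\varphi(w_0)^*w_1$ is unitary, and $\varphi(\mathcal D)=v\mathcal Dv^*$ in $V'$.

In $V[G]$, the commutant of $\mathcal D^{V'}$ is $\mathcal D$, by (†) and the non-nullity of the reals of $V'$. Taking commutants gives $\Phi(\mathcal D)=v\mathcal Dv^*$.

The projections of $\mathcal D$ form P(ω)/fin. By Theorem A, the automorphism $d\mapsto v^*\Phi(d)v$ of $\mathcal D$ is induced by an almost permutation, and hence by a unitary of $\mathcal Q$. ∎

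**Lemma 9 (ZFC).** Suppose an automorphism Φ of $\mathcal Q$ fixes $\mathcal D$ pointwise. For every partition $E=(E_k)$ of ω into finite sets, there is $u\in\mathbb T^\omega$ such that $\Phi=\operatorname{Ad}u$ on $\mathcal D[E]$.

*Proof.* By Johnson–Parrott, Φ preserves $\mathcal D[E']$ for every partition $E'$ of the basis. Let $H_k=\ell_2(E_k)$, let $F_k$ be the unitary Fourier matrix on $H_k$, and let $N_k$ be a finite $2^{-k}$-net in the unit ball of $B(H_k)$.

Identify $\bigoplus_kH_k\otimes\ell_2(N_k)$ with $H$ by a bijection of standard bases. For $x\in\prod_kN_k$, let $v_x\in\mathcal Q$ be the image of the isometry sending $\xi\in H_k$ to $\xi\otimes\delta_{x_k}$. This isometry sends basis vectors to basis vectors. It follows that $v_x^*\Phi(v_x)$ is a unitary commuting with $\mathcal D$, and that
$$\Phi(v_x)=v_xw_x\quad\text{for a unitary }w_x\in\mathcal D.$$

Consider the block-diagonal operators $\bigoplus_k\bigoplus_{y\in N_k}y$ and $\bigoplus_k\bigoplus_{y\in N_k}F_k$. Their images under $\Phi\circ\pi$ have contractive block-diagonal lifts, with blocks $c_k(y)$ and $f_k(y)$ respectively. Write $c(x)=\pi\bigoplus_kc_k(x_k)$, define $f(x)$ likewise, and put $F=\pi\bigoplus_kF_k$. Compressing by $v_x$ gives
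$$\Phi\Big(\pi\bigoplus_kx_k\Big)=w_x^*c(x)w_x,\qquad \Phi(F)=w_x^*f(x)w_x.\tag{5}$$

Fix a lift $\bigoplus_kF'_k$ of $\Phi(F)$. For each $y\in N_k$, choose a diagonal unitary $d=d_k(y)$ minimizing $\|d^*f_k(y)d-F'_k\|$. Put $d(x)=\pi\bigoplus_kd_k(x_k)$. By (5) and minimality, $d(x)^*f(x)d(x)=\Phi(F)$. Thus $w_x^*d(x)\in\mathcal D$ commutes with $\Phi(F)$, and hence with $F$.

For a diagonal matrix $z$ on $H_k$ and $n=|E_k|$, evaluation at $\delta_i$ gives
$$\|[z,F_k]\|\ge\Big(\frac1n\sum_j|z_j-z_i|^2\Big)^{1/2}\ge\Big|z_i-\frac1n\sum_jz_j\Big|.$$
So $w_x^*d(x)$ is central in $\mathcal D[E]$. We may therefore replace $w_x$ by $d(x)$ in (5).

Define $\Lambda_k(y)=d_k(y)^*c_k(y)d_k(y)$ for $y\in N_k$. Extend $\Lambda_k$ to the unit ball using a Borel nearest-point map, and put $\Lambda_k(a)=\|a\|\Lambda_k(a/\|a\|)$ for $\|a\|>1$. Since Φ fixes the block-scalar operators,
$$\Phi\Big(\pi\bigoplus_ka_k\Big)=\pi\bigoplus_k\Lambda_k(a_k)$$
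for every bounded sequence $(a_k)$.

The errors of $\Lambda_k$ in the hypothesis of Ulam stability tend to zero. Otherwise, witnesses chosen in infinitely many coordinates would contradict that Φ is a \*-homomorphism. So there are \*-homomorphisms whose distance from $\Lambda_k$ on the unit ball tends to zero. For large $k$ they are unital, and hence are conjugations by unitaries $u_k$.

Thus $\pi\bigoplus_ku_k$ implements Φ on $\mathcal D[E]$. It commutes with $\mathcal D$, so it belongs to $\mathcal D$ and has a lift in $\mathbb T^\omega$. ∎

## 8. Proof of Theorem C

Recall that OCA says that every open graph on a separable metric space either has an uncountable clique or is countably chromatic. It implies 𝔟 = ℵ₂, and OCA + 𝔠 = ℵ₂ is consistent relative to ZFC [T].

Assume $V\models\mathrm{OCA}+\mathfrak c=\aleph_2$. Fix in $V$ a $<^*$-increasing dominating sequence $(f_\alpha)_{\alpha<\omega_2}$ of strictly increasing functions. It remains dominating in $V[G]$. Put
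$$\Gamma_\alpha^n=\{(i,j):n\le i\le j\le f_\alpha(i)\},\qquad \Gamma_\alpha=\Gamma_\alpha^0.$$
For $u,v\in\mathbb T^\omega$, define pseudometrics
$$\rho_\Gamma(u,v)=\sup_{(i,j)\in\Gamma}|u_i\bar u_j-v_i\bar v_j|,\qquad \rho_\alpha(u,v)=\lim_n\rho_{\Gamma_\alpha^n}(u,v).$$
Then $\rho_\alpha\le\rho_\beta$ for $\alpha<\beta$.

**Lemma 10.** In $V[G]$, suppose $(u_\alpha)_{\alpha<\omega_2}$ satisfies $\rho_\alpha(u_\alpha,u_\beta)=0$ whenever $\alpha<\beta$. Then there is $u\in\mathbb T^\omega$ with $\rho_\alpha(u,u_\alpha)\le1/4$ for all α.

*Proof.* It suffices to obtain the inequality for cofinally many α. Work in $V$. Below any condition the forcing is isomorphic to $\mathbb M_\kappa$. We may therefore assume the hypothesis is forced by 1, and find one condition forcing the conclusion.

*Reduction to countably many coordinates.* Represent $u_\alpha$ by a Borel function of a countable set $s_\alpha$ of coordinates. After reindexing, assume every $s_\alpha\subseteq\omega_2$.

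By pressing down on the ordinals of cofinality ω₁, there is $\gamma<\omega_2$ such that $s_\alpha\cap\alpha\subseteq\gamma$ for ℵ₂ many α. Since γ is the union of an increasing ω₁-chain of countable sets, a single countable $s$ contains $s_\alpha\cap\alpha$ for ℵ₂ many α. Thinning out gives an unbounded $T\subseteq\omega_2$ on which the sets $s_\alpha\setminus s$ are pairwise disjoint.

Given $\alpha\in T$, take $\beta>\alpha$ in $T$. By Fubini's theorem, we can fix the coordinates in $s_\beta\setminus s$ so that $u_\beta$ becomes a function $u'_\alpha$ on $2^s$ with $\rho_\alpha(u_\alpha,u'_\alpha)=0$ almost surely. Replacing $u_\alpha$ by $u'_\alpha$ changes neither the hypothesis nor the conclusion. So assume that all $u_\alpha$ with $\alpha\in T$ are functions on $2^s$.

*The open graph.* Identify $\alpha\in T$ with $(f_\alpha,u_\alpha)$ in the separable metrizable space $\omega^\omega\times L^0(2^s,\mathbb T^\omega)$. The second factor has the topology of convergence in measure. Join α and β when
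$$\mathbb E\,\rho_{\Gamma_\alpha\cap\Gamma_\beta}(u_\alpha,u_\beta)>1/4.$$
This graph is open, since the inequality is witnessed on a finite subset of $\Gamma_\alpha\cap\Gamma_\beta$.

There is no uncountable clique. Given ℵ₁ vertices, take $\gamma\in T$ above all of them. For each of these vertices α, choose $n$ such that
$$\Gamma_\alpha^n\subseteq\Gamma_\gamma,\qquad \mathbb E\,\rho_{\Gamma_\alpha^n}(u_\alpha,u_\gamma)<1/12.$$
Uncountably many share the same $n$ and the same finite set $\Gamma=\Gamma_\alpha\setminus\Gamma_\alpha^n$. By separability, two of these satisfy $\mathbb E\,\rho_\Gamma(u_\alpha,u_\beta)<1/12$. By the triangle inequality they are not joined.

OCA now gives an unbounded $T'\subseteq T$ containing no edge.

*Passing to a limit.* The family $\{f_\alpha:\alpha\in T'\}$ is unbounded, so there are $n$ and $\alpha_m\in T'$ with $f_{\alpha_m}(n)\to\infty$. Every pair $(i,j)$ with $n\le i\le j$ belongs to $\Gamma_{\alpha_m}$ for all large $m$.

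After passing to a subsequence, the laws of $(x,u_{\alpha_m}(x))$ converge weakly to a measure μ on the compact metrizable space $2^s\times\mathbb T^\omega$. All these measures have the same first marginal. For $\beta\in T'$ and finite $\Gamma\subseteq\Gamma_\beta^n$,
$$\int\rho_\Gamma(z,u_\beta(x))\,d\mu(x,z)=\lim_m\mathbb E\,\rho_\Gamma(u_{\alpha_m},u_\beta)\le1/4.$$
To justify the equality, approximate $u_\beta$ in measure by continuous maps. The error is uniform because the first marginal is fixed. By monotone convergence, the integral bound also holds for $\Gamma=\Gamma_\beta^n$.

By disintegration, μ is the law of $(x,u(x,y))$ for a Borel function $u$, where $y$ uses countably many fresh coordinates. The random variables $g_\beta=\rho_\beta(u,u_\beta)$ therefore satisfy $\mathbb Eg_\beta\le1/4$ for $\beta\in T'$.

For $\alpha<\beta$ we have $g_\alpha\le g_\beta$ almost surely. A nondecreasing ω₂-sequence of real numbers is eventually constant, so the expectations stabilize. Hence there is a single $g$ with $g_\beta=g$ almost surely for each large $\beta\in T'$. The event $\{g\le1/4\}$ has positive measure and forces the conclusion. ∎

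*Proof of Theorem C.* Work in $V[G]$, and let Φ be an automorphism of $\mathcal Q$. By Lemma 8 we may assume that it fixes $\mathcal D$ pointwise.

For an interval partition $E$ and $u,v\in\mathbb T^\omega$, put
$$\eta_E(u,v)=\limsup_k\max_{i,j\in E_k}|u_i\bar u_j-v_i\bar v_j|.$$
Then
$$\eta_E(u,v)\le\big\|(\operatorname{Ad}u-\operatorname{Ad}v){\restriction}\mathcal D[E]\big\|\le2\eta_E(u,v).\tag{6}$$
The lower bound follows by testing on one matrix unit in each block. For the upper bound, note that $|u_i\bar u_j-v_i\bar v_j|=|u_i\bar v_i-u_j\bar v_j|$, so $u\bar v$ is asymptotically within $\eta_E(u,v)$ of a scalar on each block.

Call $E$ *α-small* if $\max E_k\le f_\alpha(\min E_k)$ for almost all $k$. We first find a single $u_\alpha$ implementing Φ on $\mathcal D[E]$ for all α-small $E$.

Take a partition into intervals $J_n=[m_n,m_{n+1})$ with $m_{n+1}>f_\alpha(m_n)$. Let $E^0$ consist of the sets $J_{2n}\cup J_{2n+1}$. Let $E^1$ consist of $J_0$ and the sets $J_{2n+1}\cup J_{2n+2}$. If $E$ is α-small, almost every block of $E$ lies in some $J_n\cup J_{n+1}$. Hence
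$$\mathcal D[E]\subseteq\mathcal D[E^0]+\mathcal D[E^1].$$

Lemma 9 gives $u^0,u^1$ implementing Φ on the two summands. They act identically on $\mathcal D[J]$, so by (6) there are $z_n\in\mathbb T$ with $\max_{i\in J_n}|u_i^0-z_nu_i^1|\to0$. We may multiply each $u^l$ by a scalar on each block of $E^l$. Doing so recursively makes every $z_n$ equal to 1. Then $\pi u^0=\pi u^1$, and we take $u_\alpha=u^0$.

For $\alpha<\beta$ we have $\rho_\alpha(u_\alpha,u_\beta)=0$. Otherwise, choose infinitely many disjoint intervals $[i,j]$, with $(i,j)\in\Gamma_\alpha$, on which the discrepancy is bounded away from zero. Together with singletons they form an α-small, hence β-small, partition. This contradicts (6).

Take $u$ from Lemma 10. Every interval partition $E$ is α-small for some α, so (6) gives
$$\big\|(\Phi-\operatorname{Ad}u){\restriction}\mathcal D[E]\big\|\le1/2.$$

Every operator is block tridiagonal modulo compact operators for some interval partition $J$ [F, §1]. Define $E^0,E^1$ from this $J$ as above. Compressing a lift of $a\in\mathcal Q$ of the same norm to the blocks of $E^0$ gives
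$$a=a^0+a^1,\qquad a^l\in\mathcal D[E^l],\qquad \|a^0\|\le\|a\|,\quad\|a^1\|\le2\|a\|.$$
Therefore $\|\Phi-\operatorname{Ad}u\|\le3/2$.

By Kadison–Ringrose [KR], an automorphism of a C\*-algebra at distance less than 2 from the identity is the exponential of a bounded \*-derivation. By Sakai [Sa], every derivation of a simple unital C\*-algebra is inner. Since $\mathcal Q$ is simple and unital, $(\operatorname{Ad}u)^{-1}\circ\Phi$ is inner, and so is Φ. ∎

## References

- [BD1] W. Brian, A. Dow, *A parametrized ♢ for the Laver property and nontrivial automorphisms of P(ω)/Fin*, arXiv:2601.19999.
- [BD2] W. Brian, A. Dow, *Nontrivial automorphisms of P(ω)/Fin in Cohen models*, arXiv:2603.07214.
- [BS] P. Borodulin-Nadzieja, D. Sobota, *There is a P-measure in the random model*, arXiv:2204.11694.
- [D] A. Dow, *Automorphisms of P(ω)/fin and large continuum*, webpages.charlotte.edu/adow/AutoLargeCfinal.pdf.
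- [DFV] B. De Bondt, I. Farah, A. Vignati, *Trivial isomorphisms between reduced products*, arXiv preprint, 2023.
- [F] I. Farah, *All automorphisms of the Calkin algebra are inner*, Ann. of Math. 173 (2011).
- [FS] I. Farah, S. Shelah, *Trivial automorphisms*, Israel J. Math. 201 (2014).
- [JP] B. E. Johnson, S. K. Parrott, *Operators commuting with a von Neumann algebra modulo the set of compact operators*, J. Funct. Anal. 11 (1972).
- [KR] R. V. Kadison, J. R. Ringrose, *Derivations and automorphisms of operator algebras*, Comm. Math. Phys. 4 (1967).
- [MV] P. McKenney, A. Vignati, *Ulam stability for some classes of C\*-algebras*, arXiv:1601.05445.
- [PW] N. C. Phillips, N. Weaver, *The Calkin algebra has outer automorphisms*, Duke Math. J. 139 (2007).
- [R] W. Rudin, *Homogeneity problems in the theory of Čech compactifications*, Duke Math. J. 23 (1956).
- [Sa] S. Sakai, *Derivations of simple C\*-algebras*, J. Funct. Anal. 2 (1968).
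- [Sh] S. Shelah, *Proper Forcing*, Lecture Notes in Math. 940, 1982.
- [So] R. M. Solovay, *Real-valued measurable cardinals*, Proc. Sympos. Pure Math. 13, Part I, 1971.
- [SS1] S. Shelah, J. Steprāns, *PFA implies all automorphisms are trivial*, Proc. Amer. Math. Soc. 104 (1988).
- [SS2] S. Shelah, J. Steprāns, *Non-trivial homeomorphisms of βN∖N without the continuum hypothesis*, Fund. Math. 132 (1989).
- [SS3] S. Shelah, J. Steprāns, *Non-trivial automorphisms of $P(\mathbb N)/[\mathbb N]^{<\aleph_0}$ from variants of small dominating number*, Eur. J. Math. 1 (2015).
- [T] S. Todorčević, *Partition Problems in Topology*, Contemp. Math. 84, 1989.
- [V] B. Veličković, *OCA and automorphisms of P(ω)/fin*, Topology Appl. 49 (1993).
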